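\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\de}{\partial}
\newcommand{\debar}{{\overline{\partial}}}
\newcommand{\h}[1]{\widehat{#1}}
\newcommand{\oo}{\infty}
\newcommand{\Oh}{{\mathcal O}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

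\title{Cohomological constraints to deformations of\\ proper K\"ahler morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f\colon X\to Y$ be a proper K\"ahler morphism of complex manifolds, with
arbitrary fibres. We show that the action of the tangent cohomology of $f$ on the
graded pieces of the Gauss--Manin system is the linear term of an
$L_\oo$-morphism with abelian target. Manetti's theorem is the case where $Y$ is a
point. It follows that $f$ has unobstructed deformations if $Y$ is Stein and $K_X$
is torsion, and that projective crepant resolutions of Stein spaces are
unobstructed. We also deduce that every fibre of a flat Calabi--Yau fibration with
smooth total space has a smooth smoothing component, even if it is nonreduced or has
nonisolated singularities.
\end{abstract}

\section*{Introduction}

Obstructions to deformations of a compact K\"ahler manifold act trivially on its
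cohomology (Clemens \cite{Cl}, Ran \cite{Ra}). Manetti \cite{Ma1} derived this
principle from an $L_\oo$-lifting of the cup product. Our purpose is to extend his
theorem from compact manifolds to proper morphisms.

Let $f\colon X\to Y$ be a proper holomorphic map of complex manifolds, and let
$n=\dim X$. The tangent complex of $f$ is
\[ T_f=\bigl[\,T_X\xrightarrow{\;df\;}f^*T_Y\,\bigr],\]
placed in degrees $0$ and $1$. For every integer $s\le n$, multiplication by
$df\in H^0(\Omega^1_X\otimes f^*T_Y)$ defines a Koszul complex
\[ \Omega^s_f=\bigl[\,\Omega_X^s\to\Omega_X^{s+1}\otimes f^*T_Y\to\cdots\to
\Omega^n_X\otimes f^*\Sym^{n-s}T_Y\,\bigr],\]
with $\Omega^s_X$ in degree $0$ (and $\Omega^p_X=0$ for $p<0$). The coherent sheaves
$\sH^{s,q}=R^qf_*\Omega^s_f$ will play the role of the Dolbeault groups. Put
\[ M_f=\bigoplus_i M_f^i,\qquad
M^i_f=\prod_{s,q}\Hom_{\Oh_Y}(\sH^{s,q},\sH^{s-1,q+i+1}).\]
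If $T_X$ acts by contraction and $f^*T_Y$ by multiplication, we get pairings
$T_f\otimes\Omega^s_f\to\Omega_f^{s-1}$, and hence linear maps
\[ \theta_p\colon H^p(X,T_f)\to M_f^{p-1}=M_f[-1]^p.\]
The hypercohomology $H^*(X,T_f)$ is the cohomology of a differential graded Lie
algebra (DGLA) $KS_f$, attached by Iacono \cite{Ia1,Ia2} to the deformations of $f$
with fixed target. Its definition, and the signs in $\theta$, are given in
Section~2.

We say that a proper morphism is \emph{locally of class $\mathcal C$} if every fibre
has an open neighbourhood admitting a proper modification which is a K\"ahler
manifold. This holds if $X$ is K\"ahler, if $f$ is projective, or if $f$ is any
proper morphism of smooth algebraic varieties.

\begin{bigthm}\label{thmA}
Let $f\colon X\to Y$ be a proper morphism of complex manifolds, locally of class
$\mathcal C$. Give $M_f[-1]$ the zero differential and the zero bracket. Then
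$\theta\colon H^*(KS_f)\to M_f[-1]$ lifts to an $L_\oo$-morphism from $KS_f$ to
$M_f[-1]$.
\end{bigthm}

If $Y$ is a point, then $T_f=T_X$ and $\sH^{s,q}=H^q(\Omega_X^s)$, and we recover
\cite[Theorem A]{Ma1}. In general neither $X$ nor $Y$ need be compact, $f$ need not
be flat or surjective, and nothing is assumed about its critical locus. The theorem
becomes false if the complexes $\Omega^s_f$ are replaced by the sheaves
$\Omega^s_X$ (Example~\ref{naive}).

The first application is a relative form of the Bogomolov--Tian--Todorov theorem.

\begin{bigcor}\label{corB}
Let $f$ be as in Theorem~\ref{thmA}.
\begin{enumerate}
\item Every obstruction to the deformations of $f$ with fixed target lies in the
kernel of $\theta_2$.
\item If $Y$ is Stein and $K_X$ is torsion near every fibre of $f$, then $KS_f$ is
quasiisomorphic to an abelian DGLA, and the deformations of $f$ with fixed target
are unobstructed.
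\end{enumerate}
\end{bigcor}

The second concerns the deformations of a manifold alone. Obstructions annihilate
canonical forms which are defined only on a suitable open subset. For compact
K\"ahler manifolds this excludes classes that the classical principle allows
(Example~\ref{newcompact}).

\begin{bigcor}\label{corC}
Let $W$ be an open subset of an $n$-dimensional complex manifold $X$, with
$H^1(W,\Oh_W)=0$. Assume that $W$ has a proper morphism $\pi$, locally of class
$\mathcal C$, to a finite dimensional Stein space.
\begin{enumerate}
\item Contraction with any obstruction to the deformations of $X$ gives the zero map
$H^q(W,\Omega_W^n)\to H^{q+2}(W,\Omega_W^{n-1})$ for every $q$.
\item If $K_W$ is torsion near every fibre of $\pi$, then $W$ has unobstructed
deformations. In particular the obstructions of $X$ vanish in $H^2(W,T_W)$.
\end{enumerate}
\end{bigcor}

Thus every holomorphically convex K\"ahler manifold with torsion canonical bundle
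and $H^1(\Oh)=0$ is unobstructed. By Grauert--Riemenschneider vanishing, so is every
projective crepant resolution of a normal Stein space. For isolated singularities
this goes back to Gross \cite[Proposition 3.4]{Gr}; see also \cite{FL}.

Corollaries~\ref{corB} and \ref{corC} are statements about deformations over Artin
rings, and make no claim of convergence. For flat morphisms, however, they give
information on a finite dimensional analytic germ.

\begin{bigthm}\label{thmD}
Let $f\colon X\to Y$ be a flat proper morphism of complex manifolds and let $X_0$ be
the fibre over $y\in Y$, with its possibly nonreduced structure. Assume that $X_0$
has a K\"ahler neighbourhood on which $K_X$ is torsion. Let $\sB$ be the base of the
semiuniversal deformation of $X_0$, and let $\varphi\colon (Y,y)\to\sB$ be a
morphism inducing $f$. Then:
\begin{enumerate}
\item The image of $\varphi$ lies in exactly one irreducible component of
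$\sB_{\mathrm{red}}$. This component is smooth, of dimension
$\dim_\C\bigl(R^1f_*T_f\otimes\C(y)\bigr)$.
\item $\sB$ is smooth if and only if $R^2f_*T_f$ is free at $y$.
\end{enumerate}
\end{bigthm}

This applies, for instance, to every fibre of a Lagrangian fibration of a compact
hyperk\"ahler manifold over a smooth base. For semistable degenerations of K3
surfaces it was found by Friedman \cite{Fr1}, who also showed that $\sB$ may have a
second component. The unobstructedness theorems for singular Calabi--Yau varieties
that we know of restrict the type of the singularities. They treat isolated
singularities \cite{Nam,Fr2}, higher Du Bois singularities \cite{Ni}, or normal and
toroidal crossings with a logarithmic structure \cite{KN,CLM,FFR}. In
Theorem~\ref{thmD} the only condition on the singularities of $X_0$ is that the
total space be smooth.

Fiorenza and Manetti \cite{FM} explained the theorem of \cite{Ma1} through Cartan
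homotopies and the period map. The K\"ahler hypothesis has since been weakened to
partial degeneration of the Fr\"olicher spectral sequence of $X$; see
\cite[Corollary 8.8.4]{Ma2} and Wan--Xia \cite{WX}. Our hypotheses do not imply
degeneration of that spectral sequence, which fails already for $X=\C$. For maps of
compact manifolds, obstructions are constrained by the semiregularity maps of
Buchweitz--Flenner \cite{BF} and Iacono \cite{Ia2}. These use global Hodge
cohomology, whereas $\theta$ is local on $Y$. Katzarkov, Kontsevich and Pantev
\cite{KKP} proved unobstructedness for tame compactified Landau--Ginzburg models by
means of the differential $d+df\wedge$, and this is the closest precedent of
Corollary~\ref{corB}.

The proof of Theorem~\ref{thmA} rests on the observation that the Cartan formulas
hold for the action of $T_f$ on the complex which computes the direct image of
$\Oh_X$ as a $\mathcal D$-module. Saito's strictness theorem \cite{Sa1,Sa2} then
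takes the place of the K\"ahler identities.

\subsection*{Notation}
Manifolds are second countable and of pure dimension. For a holomorphic vector
bundle $E$ on $X$, $A^{p,q}(E)$ is the space of global smooth $(p,q)$-forms with
values in $E$, and $KS_X=A^{0,*}(T_X)$ is the Kodaira--Spencer DGLA, with
differential $\debar$. The degree of a homogeneous element $a$ is $\bar a$, and
commutators are graded. An $L_\oo$-morphism always has the meaning of
\cite[Section 1]{Ma1}.

\section{$L_\oo$-morphisms with abelian target}

Let $K$ be a DGLA. Put $V=K[1]$ and $Q(a\odot b)=(-1)^{\bar a}[a,b]$, where degrees
are taken in $V$. The symmetric coalgebra $S(V)=\bigoplus_{m\ge0}\bigodot^mV$ carries
a codifferential $\delta$. It is the coderivation whose projection to $V$ is $d$ on
$V$, is $Q$ on $\bigodot^2V$, and is zero on the other summands.

Let $M$ be a graded vector space, and regard $M[-1]$ as a DGLA with zero operations.
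An $L_\oo$-morphism from $K$ to $M[-1]$ is the same as a linear map of degree $0$
\[ F\colon\bigoplus_{m\ge1}\textstyle\bigodot^mV\to M\qquad\text{such that}\qquad
F\circ\delta=0.\]
Its restriction to $V$ induces a map $H^*(K)\to M[-1]$. We call \emph{liftable} the
maps which arise in this way.

\begin{lem}\label{formal}
\begin{enumerate}
\item Liftable maps are stable under composition with graded linear maps on the
target, and with DGLA morphisms on the source. A family of liftable maps
$H^*(K)\to M_\alpha[-1]$ defines a liftable map to $\prod_\alpha M_\alpha[-1]$.
\item If $j\colon K'\to K$ is a quasiisomorphism of DGLAs and $\theta\circ H^*(j)$
is liftable, then $\theta$ is liftable.
\item A liftable map annihilates every obstruction of the deformation functor
$\Def_K$. If some liftable map is injective, then $K$ is quasiisomorphic to an
abelian DGLA.
\end{enumerate}
\end{lem}

\begin{proof}
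Item 1 is clear from the equation $F\circ\delta=0$. Item 2 holds because $H^*(j)^{-1}$
is induced by an $L_\oo$-morphism \cite{Ko}. For Item 3, an $L_\oo$-morphism commutes
with obstruction maps, and those of $M[-1]$ are zero \cite[Proposition 3.3]{Ma1}. If
the map is injective, we compose its lifting with a linear projection onto its image
and obtain an $L_\oo$-quasiisomorphism.
\end{proof}

By a \emph{weighted complex} we mean a direct sum $B=\bigoplus_{s\le n}B_s$ of graded
vector spaces, with two anticommuting differentials of degree $1$,
\[ D_0\colon B_s\to B_s,\qquad \de\colon B_s\to B_{s+1}.\]
The index $s$ is the \emph{weight}; it is bounded above, but not necessarily below.
We write $D=D_0+\de$ and $B_{\ge s}=\bigoplus_{t\ge s}B_t$. We say that $B$ is
\emph{degenerate} if $H^*(B_{\ge s},D)\to H^*(B_s,D_0)$ is surjective for every $s$.

The rest of this section is a version of the period map construction of
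\cite{FM,BM}; see also \cite{Ia3}, and \cite{DSV} for the next lemma. We give
complete proofs in the form we need.

\begin{lem}\label{gauge}
If $B$ is degenerate, there is an automorphism $\Phi$ of $B$, of degree $0$, such that
$D\Phi=\Phi D_0$ and $(\Phi-Id)(B_s)\subset B_{\ge s+1}$ for every $s$.
\end{lem}

\begin{proof}
Choose graded decompositions $B_s=H_s\oplus D_0N_s\oplus N_s$, where
$H_s\oplus D_0N_s$ is the kernel of $D_0$. Every $x\in H_s$ is the weight $s$
component of a $D$-cocycle in $B_{\ge s}$. Indeed, by hypothesis this is true of
$x+D_0b$ for some $b\in B_s$, and we can subtract $Db$. Define $\Phi$ on a homogeneous
basis of $H_s$ by choosing such cocycles. For $x\in N_s$ put $\Phi(x)=x$ and
$\Phi(D_0x)=Dx$. Both required relations hold. Since the weights are bounded above,
$\Phi-Id$ is locally nilpotent, so $\Phi$ is invertible.
\end{proof}

\begin{thm}\label{abstract}
Let $B$ be a degenerate weighted complex and $H=H^*(B,D_0)$. Let $a\mapsto\h a$ be a
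linear map of degree $0$ from $V=K[1]$ to the endomorphisms of $B$ of weight $-1$,
such that
\begin{equation}\label{cartan}
[\h a,\h b]=0,\qquad \h{da}=[D_0,\h a],\qquad
\h{Q(a\odot b)}=-[[\de,\h a],\h b].
\end{equation}
Then the induced map $H^*(K)\to\Hom^*_\C(H,H)[-1]$ is liftable.
\end{thm}

\begin{proof}
Let $\sE$ be the graded algebra of endomorphisms $T$ of $B$ for which there is an
integer $m$ with $T(B_s)\subset B_{\ge s-m}$ for all $s$. It is the direct sum of the
subalgebra $\sE_-$ of operators which strictly lower the weight and the subalgebra
$\sE_+$ of operators which preserve every $B_{\ge s}$. Both are stable under
$[D_0,\,\cdot\,]$, and $\Phi^{\pm1}\in\sE_+$.

Consider the convolution algebra $R=\Hom^*(S(V),\sE)=R_-\oplus R_+$, where
$R_\pm=\Hom^*(S(V),\sE_\pm)$. We identify $\sE$ with the subalgebra of maps supported
on $\bigodot^0V=\C$. Power series in an element vanishing on $\bigodot^0V$ are well
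defined in $R$. There are two derivations of $R$ of degree $1$,
\[ \nabla\alpha=[D,\alpha]-(-1)^{\bar\alpha}\alpha\circ\delta,\qquad
\nabla_0\alpha=[D_0,\alpha]-(-1)^{\bar\alpha}\alpha\circ\delta.\]
The second preserves $R_-$ and $R_+$, and Lemma~\ref{gauge} gives
$\nabla_0(\Phi^{-1}\alpha\Phi)=\Phi^{-1}(\nabla\alpha)\Phi$.

Let $\iota,\lambda\in R$ be the maps supported on $V$ with $\iota(a)=\h a$ and
$\lambda(a)=[\de,\h a]$. Note that $\lambda\in R_+$. By \eqref{cartan},
\[ (\nabla\iota)(a)=[\de,\h a],\qquad
(\nabla\iota)(a\odot b)=[[\de,\h a],\h b]=\tfrac12[\lambda,\iota](a\odot b),\]
and $\nabla\iota$ vanishes on the other symmetric powers. Hence
$\nabla\iota=\lambda+\frac12[\lambda,\iota]$. The values of $[\lambda,\iota]$ have the
form $\h c$, so $[\iota,[\lambda,\iota]]=0$. Therefore
\[ e^{\iota}\,\nabla(e^{-\iota})
=-\sum_{k\ge0}\frac{(\operatorname{ad}\iota)^k}{(k+1)!}\nabla\iota
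=-\lambda-\tfrac12[\lambda,\iota]-\tfrac12[\iota,\lambda]=-\lambda.\]
It follows that $G=\Phi^{-1}e^{-\iota}\Phi$ satisfies
$G^{-1}\nabla_0G=-\Phi^{-1}\lambda\Phi\in R_+$.

We now factor $G=G_-G_+$, with $G_-\in 1+R_-$ and $G_+\in R_+$, both equal to the
identity on $\bigodot^0V$. Their components on $\bigodot^mV$, $m\ge 1$, are determined
recursively by
\[ G_-^{(m)}+G_+^{(m)}=G^{(m)}-\sum_{0<k<m}G_-^{(k)}G_+^{(m-k)}.\]
The Leibniz rule gives
\[ G_-^{-1}\nabla_0G_-=G_+(G^{-1}\nabla_0G)G_+^{-1}-(\nabla_0G_+)G_+^{-1}.\]
The left side is in $R_-$ and the right side is in $R_+$. So $\nabla_0G_-=0$, that is,
\begin{equation}\label{chain}
G_-(\delta x)=[D_0,G_-(x)]\qquad\text{for every }x\in S(V).
\end{equation}

Choose weight preserving maps $i\colon H\to B$ and $h\colon B\to H$ of degree $0$,
with $D_0i=0$ and $hD_0=0$, which induce the identity in cohomology. Writing $T_{-1}$
for the component of weight $-1$ of an operator $T$, define
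\[ F(x)=-h\,G_-(x)_{-1}\,i.\]
By \eqref{chain} we have $F\circ\delta=0$. For $a\in V$, the operator $G_-(a)$ is the
part of negative weight of $-\Phi^{-1}\h a\Phi$, which is $-\h a$. Hence
$F(a)=h\h ai$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}

We first write $\theta$ in terms of differential forms. Consider the graded
commutative algebra
\[ B=\bigoplus_{p,q,k}A^{p,q}(f^*\Sym^kT_Y),\qquad D_0=\debar+df\wedge,\]
where the displayed summand has degree $p+q$ and weight $p-k$. Then $(B_s,D_0)$ is the
Dolbeault complex of $\Omega^s_f[-s]$. Put $N=A^{0,*}(f^*T_Y)$. The Dolbeault complex
of $T_f$ is
\[ L^p=KS_X^p\oplus N^{p-1},\qquad
d(\xi,g)=\bigl(\debar\xi,\ \debar g-(-1)^p\,df(\xi)\bigr).\]
For $\xi\in KS^p_X$, let $\h\xi$ be the contraction with $\xi$. If locally
$\xi=\phi\,\de/\de z_i$, then $\h\xi(\eta)=\phi\wedge(\de/\de z_i\,\lrcorner\,\eta)$.
This is a derivation of $B$ of degree $p-1$, and $\h\xi(df)=df(\xi)$. For
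$a=(\xi,g)\in L$ we set
\[ \h a(\eta)=\h\xi(\eta)-g\wedge\eta .\]
This operator has weight $-1$.

\begin{lem}\label{firsttwo}
For $a,b\in L$ we have $[\h a,\h b]=0$ and $\h{da}=[D_0,\h a]$.
\end{lem}

\begin{proof}
Contractions commute with one another and annihilate $(0,q)$-forms, which gives the
first identity. The second is the sum of the identities
\[ [\debar,\h\xi]=\h{\debar\xi},\qquad [df\wedge,\h\xi]=(-1)^p\,df(\xi)\wedge,\qquad
[D_0,-g\wedge]=-\debar g\wedge .\qedhere\]
\end{proof}

The operator $\h a$ comes from an $\Oh_X$-linear morphism of sheaves. So a class
$[a]\in H^p(L)=H^p(X,T_f)$ induces $\Oh_Y$-linear maps $\sH^{s,q}\to\sH^{s-1,q+p}$.
This is the definition of $\theta_p$.

Next we recall the DGLA $KS_f$ from \cite{Ia1,Ia2}. By pull-back, $KS_X$ is a
subalgebra of $KS_{X\times Y}$. Let $\nu\colon KS_{X\times Y}\to N$ be the restriction
to the graph of $f$, followed by $(v_X,v_Y)\mapsto v_Y-df(v_X)$. It is a surjective
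morphism of complexes. Its kernel consists of the elements tangent to the graph, and
is a subalgebra. Define
\[ KS_f=\bigl\{\alpha(t)+\beta(t)\,dt\in KS_{X\times Y}\otimes\C[t,dt]\ \bigm|\
\alpha(0)\in KS_X,\ \nu(\alpha(1))=0\bigr\}.\]
In degree $p$ the differential is
$d(\alpha+\beta\,dt)=\debar\alpha+((-1)^p\alpha'+\debar\beta)\,dt$. Restriction over an
open subset of $Y$, and pull-back to an unramified covering of $X$, induce morphisms
of these DGLAs.

If $Y$ is open in $\C^r$, with coordinates $y_1,\dots,y_r$, we write
$u_k=\de/\de y_k$. Then $B=A^{*,*}[u_1,\dots,u_r]$ and $df=\sum u_k\,df_k$. The
operator $\de$ acts on the coefficients and anticommutes with $D_0$, so that $B$ is a
weighted complex. For $\xi\in KS_X$ and $g\in N$ we put $\xi(g)=\h\xi(\de g)\in N$.

\begin{lem}\label{model}
The map
\[ \rho\colon KS_f\to L,\qquad
\rho(\alpha+\beta\,dt)=\Bigl(\alpha(0),\ -\int_0^1\nu(\beta(t))\,dt\Bigr),\]
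is a quasiisomorphism of complexes. If $Y$ is open in $\C^r$, then the bracket
\[ [(\xi,0),(\xi',0)]=([\xi,\xi'],0),\quad [(\xi,0),(0,g)]=(0,\xi(g)),\quad
[(0,g),(0,g')]=0\]
makes $L$ a DGLA, there is a DGLA morphism $j\colon L\to KS_f$ with $\rho j=Id$, and
the three identities \eqref{cartan} hold for $V=L[1]$.
\end{lem}

\begin{proof}
We have $\nu(\alpha(1))=0$ and $\nu(\alpha(0))=-df(\alpha(0))$, so $\rho$ commutes with
the differentials. It also commutes with the surjections of $KS_f$ and $L$ onto
$KS_X$, and it suffices to compare their kernels. The map $\nu$ sends the first kernel
onto the complex of elements of $N\otimes\C[t,dt]$ which vanish at $t=0$ and at $t=1$.
Its kernel there is the acyclic complex of elements of $(\ker\nu)\otimes\C[t,dt]$
which vanish at $t=0$. Integration is a quasiisomorphism from the former complex to
$N[-1]$. This proves the first assertion.

Now let $Y\subset\C^r$. Regard $g=\sum g_ku_k\in N$ as the element
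$\sum g_k\,\de/\de y_k$ of $KS_{X\times Y}$, with coefficients pulled back from $X$, and
put
\[ j(\xi,g)=\xi+t\,df(\xi)-g\,dt.\]
Since $\nu(g)=g$, the map $j$ takes values in $KS_f$ and $\rho j=Id$. The formulas for
the two differentials show that $dj=jd$. In $KS_{X\times Y}$ we have
\[ [\xi,g]=\xi(g),\qquad [g,g']=0,\qquad
df([\xi,\xi'])=[\xi,df(\xi')]+[df(\xi),\xi'].\]
Thus the image of $j$ is a subalgebra, and the induced bracket on $L$ is the stated
one.

It remains to check the third identity of \eqref{cartan}. Both sides are graded
symmetric in $a,b$, because $[\h a,\h b]=0$. For $a,b\in KS_X$ it is the usual Cartan
formula \cite[Lemma 2.1]{Ma1}. For $a,b\in N$ both sides vanish. For $a=(\xi,0)$ and
$b=(0,g)$, the operator $[\de,\h\xi]$ is a derivation and $\h\xi(g)=0$. Hence
\[ -[[\de,\h a],\h b]=\bigl([\de,\h\xi](g)\bigr)\wedge
=-(-1)^{\bar a}\,\xi(g)\wedge=\h{Q(a\odot b)}.\qedhere\]
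\end{proof}

We identify $H^*(KS_f)$ with $H^*(X,T_f)$ by means of $\rho$.

Still assuming $Y\subset\C^r$, consider the complex of sheaves
\[ \sK=\Bigl(\Omega_X^*[u_1,\dots,u_r],\ d+\sum u_k\,df_k\wedge\Bigr),\qquad
\sK_{\ge s}=\bigoplus_{p-|I|\ge s}\Omega^p_X\,u^I.\]
We have $\sK_{\ge s}/\sK_{\ge s+1}=\Omega^s_f[-s]$, and $(B_{\ge s},D)$ is the Dolbeault
complex of $\sK_{\ge s}$. Up to the sign of the $u_k$ and a renumbering of the
filtration, $Rf_*\sK[n]$ is the direct image of $\Oh_X$ as a filtered
$\mathcal D$-module, computed through the graph embedding. Saito's strictness and hard
Lefschetz theorems, stated in \cite{Sa1} and with a corrected proof in
\cite[Theorem 1]{Sa2}, therefore give the following.

\begin{thm}[Saito]\label{saito}
Let $Y\subset\C^r$ be open, let $f\colon X\to Y$ be proper, and let $\omega$ be a
K\"ahler form on $X$.
\begin{enumerate}
\item The maps $R^if_*\sK_{\ge s+1}\to R^if_*\sK_{\ge s}$ are injective for all $i,s$.
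\item If $s+q=n-k$ with $k\ge0$, then multiplication by $\omega^k$ is an isomorphism
$\sH^{s,q}\to\sH^{s+k,q+k}$.
\end{enumerate}
\end{thm}

\begin{prop}\label{degenerate}
Let $f$ be as in Theorem~\ref{thmA}, with $Y$ a ball in $\C^r$. Then the weighted
complex $B$ is degenerate, and $H^{s+q}(B_s,D_0)=\Gamma(Y,\sH^{s,q})$.
\end{prop}

\begin{proof}
We first show that Item 1 of Theorem~\ref{saito} holds for $f$. This is local on $Y$,
so we may assume that there is a proper modification $\sigma\colon X'\to X$ with $X'$
K\"ahler. Let $\sK'$ be the complex attached to $f'=f\sigma$. The complex $\sK_{\ge s}$
can be resolved by currents as well as by smooth forms. The push-forward $\sigma_*$,
from forms on $X'$ to currents on $X$, preserves bidegrees and commutes with $\de$,
$\debar$ and $df_k\wedge$. Moreover $\sigma_*\sigma^*$ is the inclusion of forms into
currents. So the first arrow in
\[ R^if_*\sK_{\ge s+1}\xrightarrow{\ \sigma^*\ }R^if'_*\sK'_{\ge s+1}
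\longrightarrow R^if'_*\sK'_{\ge s}\]
is injective, and the second is injective by Theorem~\ref{saito}. The composite
factors through $R^if_*\sK_{\ge s}$, which proves the claim.

We thus have exact sequences
\[ 0\to R^if_*\sK_{\ge s+1}\to R^if_*\sK_{\ge s}\to\sH^{s,i-s}\to0.\]
The sheaves $\sH^{s,q}$ are coherent by Grauert's theorem, and $\sK_{\ge n+1}=0$. By
Cartan's Theorem B and descending induction on $s$, none of these sheaves has higher
cohomology on $Y$. The Leray spectral sequence then identifies
$H^i(B_{\ge s})\to H^i(B_s)$ with
$\Gamma(Y,R^if_*\sK_{\ge s})\to\Gamma(Y,\sH^{s,i-s})$, and this map is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Cover $Y$ by coordinate balls $U$. Let $f_U\colon f^{-1}(U)\to U$ be the restriction
of $f$, and put $H_U=\bigoplus_{s,q}\Gamma(U,\sH^{s,q})$, graded by $s+q$. By
Lemma~\ref{model} and Proposition~\ref{degenerate}, Theorem~\ref{abstract} applies to
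the DGLA $L$ of $f_U$. By Lemma~\ref{formal}(2), the natural map
$H^*(KS_{f_U})\to\Hom^*_\C(H_U,H_U)[-1]$ is liftable. By Lemma~\ref{formal}(1), so is
the composite
\[ H^*(KS_f)\xrightarrow{\ \theta\ }M_f[-1]\longrightarrow
\prod_U\Hom_\C^*(H_U,H_U)[-1].\]
The second arrow is injective, because a coherent sheaf on $U$ is generated by its
global sections. Composing with a graded linear left inverse of this arrow, we
conclude that $\theta$ is liftable.
\end{proof}

\begin{remark}
The lifting depends on choices of linear splittings. If $Y$ is a point and $X$ is
K\"ahler, a K\"ahler metric determines all of them. Take for $i$ and $h$ the inclusion
of harmonic forms and the harmonic projection, and take $\Phi=Id-\tau$, where
$\tau=G_{\debar}\debar^*\de$ is the operator used in \cite{Ma1}. The identities
$[\debar,\tau]=\de$ and $\de\tau=0$ give $D\Phi=\Phi D_0$. So in that case the lifting
is canonically attached to the metric, as in \cite{Ma1}.
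\end{remark}

\section{Applications to deformation theory}

A deformation of $f$ with fixed target over a local Artinian $\C$-algebra $A$ consists
of a deformation $X_A$ of $X$ and a morphism $X_A\to Y$ extending $f$. We recall the
standard facts about the resulting functor $\Def_f$ (see \cite{Ho,BF,Ia2}). Its tangent
space is $H^1(X,T_f)$. For a small extension $A'\to A$ with kernel $J$, every element of
$\Def_f(A)$ has an obstruction class in $H^2(X,T_f)\otimes J$, which vanishes if and
only if the element lifts to $A'$. This class is built from local liftings on a Stein
covering of $X$, so compactness plays no role. It is compatible with restriction over
open subsets of $Y$, and its image in $H^2(X,T_X)\otimes J$ is the obstruction class of
$X_A$. By an \emph{obstruction} we mean the image of such a class under a linear
functional on $J$.

If $Y$ is open in $\C^r$, then $\Def_f$ is the functor $\Def_L$, with its usual
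obstruction theory. Indeed, the Maurer--Cartan equation for
$(\xi,g)\in L^1\otimes\mathfrak m_A$ is
\[ \debar\xi+\tfrac12[\xi,\xi]=0,\qquad (\debar+\xi)(f_k+g_k)=0\quad(k=1,\dots,r).\]
The first equation says that the kernel of $\debar+\xi$, on smooth functions with
values in $A$, is the structure sheaf of a deformation $X_A$ \cite[Chapter 8]{Ma2}. The
second says that $f+g$ is holomorphic on $X_A$. The gauge group is the same as that of
$KS_X$, and acts by isomorphisms of such pairs.

\begin{proof}[Proof of Corollary~\ref{corB}]
Let $o$ be an obstruction of $\Def_f$. Over a coordinate ball $U\subset Y$ it restricts
to an obstruction of the DGLA $L$ of $f_U$. By Theorem~\ref{thmA} and
Lemmas~\ref{formal} and \ref{model}, the sheaf morphisms which make up $\theta_2(o)$
vanish on $U$. This proves Item 1.

For Item 2, cover $Y$ by coordinate balls $U$ such that $K_X$ is torsion on
$f^{-1}(U)$. For each $U$ choose a finite unramified covering $X'_U\to f^{-1}(U)$
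carrying a holomorphic volume form $\eta$. The induced map $f'_U\colon X'_U\to U$ is
proper and locally of class $\mathcal C$. Consider the composite
\[ H^*(X,T_f)\to\prod_UH^*(f^{-1}(U),T_f)\to\prod_UH^*(X'_U,T_{f'_U})
\xrightarrow{\ \theta\ }\prod_UM_{f'_U}[-1].\]
It is liftable by Theorem~\ref{thmA} and Lemma~\ref{formal}. We claim that each arrow
is injective. For the first, $H^p(X,T_f)=\Gamma(Y,R^pf_*T_f)$ because $Y$ is Stein. For
the second, the normalized trace is a left inverse. For the third, $D_0\eta=0$, and
$a\mapsto\h a(\eta)$ is, up to a shift, an isomorphism between the complexes $L$ and
$B_{n-1}$ of $f'_U$. So $\theta_p$ followed by evaluation at
$\eta\in\Gamma(U,\sH^{n,0})$ is an isomorphism onto $\Gamma(U,\sH^{n-1,p})$.

By Lemma~\ref{formal}(3), $KS_f$ is quasiisomorphic to an abelian DGLA. The same
applies to each $f_U$, so every obstruction of $\Def_f$ vanishes on each $f^{-1}(U)$.
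Since the first arrow is injective, it is zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
We may assume that the target of $\pi$ is reduced. It then has a proper injective
holomorphic map to some $\C^r$ \cite{Nar}. Composing, we get a proper map
$f\colon W\to\C^r$ with the same nonempty fibres as $\pi$. Since $H^1(W,\Oh_W)=0$,
every holomorphic function on $W$ extends to every deformation $W_A$, by induction on
the length of $A$. Hence $\Def_f(A)\to\Def_W(A)$ is surjective for all $A$. Item 2 now
follows from Corollary~\ref{corB}(2).

If $o$ is an obstruction of $X$, then $o|_W$ is an obstruction of $W$. It is therefore
the image of an obstruction $o_f$ of $\Def_f$. We have $\Omega_f^n=\Omega^n_W$, and
contraction with $o|_W$ is the composite
\[ H^q(W,\Omega^n_W)=\Gamma(\C^r,\sH^{n,q})\xrightarrow{\theta_2(o_f)}
\Gamma(\C^r,\sH^{n-1,q+2})\to H^{q+2}(W,\Omega_W^{n-1}),\]
where the last arrow is induced by the projection $\Omega_f^{n-1}\to\Omega_W^{n-1}$.
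This composite is zero by Corollary~\ref{corB}(1).
\end{proof}

In the next two examples we use the following remark. Let $S$ be a compact surface,
and let $\eta$ be the differential of the tautological $2$-form on the total space of
$K_S$. Local sections of $K_S$ act on this total space by translations, so a generator
$e$ of $H^2(S,K_S)$ defines a class in the second cohomology of its tangent sheaf. The
contraction of this class with $\eta$ restricts on the zero section to
$\pm e\in H^2(S,\Omega_S^2)$. In particular it is not zero.

\begin{example}\label{newcompact}
Let $S=\PP^2$ and $X=\PP(\Oh_S\oplus K_S)$. Let $W$ be a small disc bundle around the
zero section of $K_S$; it is the crepant resolution of a Stein neighbourhood of the
vertex of $\C^3/\mu_3$. Translations extend to $X$, so the restriction
$H^2(X,T_X)\to H^2(W,T_W)$ is nonzero. This remains true if we blow up any disjoint
smooth rational curves $C_i$ away from $W$, since the second cohomology of the tangent
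sheaf of the blow-up surjects onto $H^2(X,T_X)$ (because $H^2(C_i,N_{C_i})=0$). These
threefolds have no odd cohomology, so the map $\theta_2$ of \cite{Ma1} is zero and
imposes no condition. Corollary~\ref{corC} confines their obstructions to a proper
subspace.
\end{example}

\begin{example}\label{naive}
Let $S=\PP^1\times\PP^1$ and let $W$ be the total space of $\Oh(-2,0)\oplus K_S$, with
local fibre coordinates $v,w$. The dual bundle is globally generated and its symmetric
powers have no higher cohomology. So $W$ is a K\"ahler fourfold with a proper map
$f\colon W\to\C^r$, and $H^i(W,\Oh_W)=0$ for $i>0$. Let $\phi$ and $\psi$ be Dolbeault
representatives of generators of $H^1(S,\Oh(-2,0))$ and $H^1(S,\Oh(0,-2))$. Then
\[ \xi=\phi\,\frac{\de}{\de v}+\psi\,v\frac{\de}{\de w}\]
is a first order deformation of $W$, to which $f$ extends. Its primary obstruction is
$\frac12[\xi,\xi]=\phi\wedge\psi\,\de/\de w$, and $\phi\wedge\psi$ generates
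$H^2(S,K_S)$. By the remark above, this obstruction acts nontrivially on the pull-back
of $\eta$, which lies in $H^0(W,\Omega^3_W)$.

Thus $\Omega^n$ cannot be replaced by $\Omega^{n-1}$ in Corollary~\ref{corC}(1), and
$\sH^{s,q}$ cannot be replaced by $R^qf_*\Omega_X^s$ in Theorem~\ref{thmA}.
\end{example}

\begin{example}
The hypothesis $H^1(W,\Oh_W)=0$ is needed in Corollary~\ref{corC}. Let $W=T\times\C$,
where $T$ is a $2$-dimensional torus with linear coordinates $z_1,z_2$, and let $x$ be
the coordinate on $\C$. The first order deformation
$d\bar z_1\,\de/\de x+d\bar z_2\,x\,\de/\de x$ has the nonzero obstruction
$d\bar z_1\wedge d\bar z_2\,\de/\de x$, as in the classical example of Kodaira and
Spencer on $T\times\PP^1$.

The Stein hypothesis is needed in Corollary~\ref{corB}(2). In Serre's example, a ruled
surface $Y$ contains an elliptic curve $X$ with trivial normal bundle and Stein
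complement. The inclusion has a nonzero first order deformation. If it were
unobstructed, then $X$ would move to a compact curve disjoint from $X$, which is
impossible.
\end{example}

\section{Deformations of singular fibres}

In this section $f$ is as in Theorem~\ref{thmD}. After shrinking $Y$ we may assume that
it is a ball, that $X$ is K\"ahler, and that $K_X$ is torsion. We write
\[ \Oh=\Oh_{Y,y},\qquad \mu=\dim_\C\bigl(R^1f_*T_f\otimes\C(y)\bigr),\]
and we denote by $\C$ the residue field of $\Oh$. Let $E$ be a minimal complex of finite
free $\Oh$-modules representing $(Rf_*T_f)_y$. Minimal means that the differential of
$E\otimes\C$ is zero.

The semiuniversal deformation of $X_0$ exists by \cite{Gra}. We use its versality in the
usual strong form \cite{Fl}: given a deformation of $X_0$ over a germ, every morphism to
$\sB$ which induces it over a closed subgerm extends to a morphism which induces it over
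the whole germ, compatibly with the given identification of the families.

\begin{lem}\label{split}
There is a decomposition $E^1=\Oh^\mu\oplus P$ such that the differential $E^1\to E^2$ is
zero on $\Oh^\mu$ and injective on $P$. Moreover $P=0$ if and only if $R^2f_*T_f$ is free
at $y$.
\end{lem}

\begin{proof}
Call a complex \emph{split} if it is quasiisomorphic to the direct sum of its shifted
cohomology modules. This property passes to direct summands in the derived category.
Put $C_s=(Rf_*\Omega^s_f)_y$. The K\"ahler form acts on the bounded complex
$\bigoplus_sC_s[n-s]$ as an $\Oh$-linear endomorphism of degree $2$. By
Theorem~\ref{saito}(2), its $k$-th power maps $H^{-k}$ isomorphically onto $H^k$ for all
$k\ge 0$. By Deligne's criterion \cite{De}, a bounded complex with such an endomorphism
is split. Hence every $C_s$ is split.

Since $f$ is flat, $C_s\otimes^L\C$ computes the hypercohomology of $\Omega_f^s|_{X_0}$,
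which vanishes in negative degrees. By the splitting,
$\operatorname{Tor}_i(\sH^{s,q}_y,\C)$ is a direct summand of $H^{q-i}(C_s\otimes^L\C)$.
So $\sH_y^{s,q}$ has projective dimension at most $q$. For $q\ge1$,
Theorem~\ref{saito}(2) gives
\[ \sH^{n-1,q}\cong\sH^{n-q,1}.\]
Therefore every cohomology module of $C_{n-1}$ has projective dimension at most $1$.

If $K_X$ is trivial, then $T_f\cong\Omega_f^{n-1}$, so $E$ is quasiisomorphic to
$C_{n-1}$. In general, the trace makes $E$ a direct summand of the corresponding complex
for a finite unramified covering of $X$ with trivial canonical bundle. In both cases $E$
is split, and each $H^q(E)$ has a minimal free resolution
\[ 0\to P_1^q\to P_0^q\to H^q(E)\to0.\]
By uniqueness of minimal complexes, $E$ is the direct sum of the complexes
$P^q_1\to P^q_0$, placed in degrees $q-1$ and $q$. Thus $E^1=P_0^1\oplus P^2_1$ with
$P^1_0=\Oh^\mu$, and we take $P=P^2_1$.
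\end{proof}

\begin{lem}\label{differentials}
The $\Oh$-module $\Omega=(\varphi^*\Omega^1_{\sB})_y$ is the direct sum of $\Oh^\mu$ and
a torsion module. The embedding dimension of $\sB$ is $\mu+\operatorname{rank}P$.
\end{lem}

\begin{proof}
For a finite $\Oh$-module $J$, let $Y[J]$ be the germ whose local ring is the trivial
square zero extension $\Oh\oplus J$. The map $f$ is flat and $T_f$ is dual to its
cotangent complex. So the extensions of $f$ to a flat family over $Y[J]$ are classified,
functorially in $J$, by
\[ R^1f_*(T_f\otimes f^*J)_y=H^1(E\otimes J).\]
The extensions of $\varphi$ to $Y[J]$ are the derivations $\Oh_\sB\to J$, that is, the
elements of $\Hom(\Omega,J)$. Pulling back the semiuniversal family gives a natural
transformation
\[ \Hom(\Omega,J)\to H^1(E\otimes J).\]
It is surjective by versality. For $J=\C$ it is the Kodaira--Spencer map of the
semiuniversal family, so it is bijective.

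Let $\Gamma$ be the cokernel of the transposed differential $(E^2)^\vee\to(E^1)^\vee$. Then
$\Hom(\Gamma,J)$ is the module of $1$-cocycles of $E\otimes J$. This gives a second natural
surjection $\Hom(\Gamma,J)\to H^1(E\otimes J)$, which is bijective for $J=\C$ because $E$ is
minimal.

By Yoneda's lemma, each of these two surjections factors through the other. We obtain
homomorphisms $\Omega\to \Gamma$ and $\Gamma\to\Omega$ which become isomorphisms after tensoring with
$\C$. They are surjective by Nakayama's lemma. A surjective endomorphism of a finite module
is bijective, so $\Omega\cong \Gamma$. By Lemma~\ref{split}, $\Gamma$ is the direct sum of $\Oh^\mu$ and
the cokernel of $(E^2)^\vee\to P^\vee$. This cokernel is torsion because $P\to E^2$ is
injective. Finally, the embedding dimension of $\sB$ is
$\dim(\Omega\otimes\C)=\operatorname{rank}E^1$.
\end{proof}

The last step passes from the unobstructedness of a map to the smoothness of the branch
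which contains its image. For arcs, a result of this kind is due to Bourqui and Sebag
\cite{BS}.

\begin{proof}[Proof of Theorem~\ref{thmD}]
The $\mu$ projections $\Omega\to\Oh$ given by Lemma~\ref{differentials} are derivations
$v_1,\dots,v_\mu\colon\Oh_\sB\to\Oh$. Their values at $y$ are linearly independent tangent
vectors of $\sB$. Put
\[ A_k=\C[t_1,\dots,t_\mu]/(t_1,\dots,t_\mu)^{k+1}.\]
The homomorphism $\varphi^*+\sum t_iv_i$ defines a morphism
$\varphi_1\colon (Y,y)\times\Spec A_1\to\sB$. After shrinking the ball $Y$, the pull-back of
the semiuniversal family by $\varphi_1$ is a deformation $X_1\to Y$ of $f$ over $A_1$.

By Corollary~\ref{corB}(2), it extends to a compatible sequence of deformations $X_k\to Y$
over $A_k$. The space $X_k$ is flat over $A_k$ and $f$ is flat, so $X_k\to Y\times\Spec A_k$
is flat by the fibrewise criterion. By versality these families are induced by compatible
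morphisms $\varphi_k\colon(Y,y)\times\Spec A_k\to\sB$. In the limit we get a local
homomorphism
\[ \psi\colon\Oh_\sB\to\Oh[[t_1,\dots,t_\mu]],\qquad
\psi\equiv\varphi^*+\sum t_iv_i\mod (t_1,\dots,t_\mu)^2.\]
The target is a domain, so $\ker\psi$ contains a minimal prime of $\Oh_\sB$. Let $\sB'$ be the
corresponding irreducible component of $\sB_{\mathrm{red}}$. It contains the image of
$\varphi$, because $\ker\psi\subset\ker\varphi^*$. Reducing the coefficients of $\psi$ modulo
the maximal ideal of $\Oh$, and completing, we obtain
\[ \overline\psi\colon\h\Oh_{\sB'}\to\C[[t_1,\dots,t_\mu]].\]
This map is surjective, since the vectors $v_i(y)$ are linearly independent.

Now choose small representatives of all the germs. By Lemma~\ref{differentials}, for a general
$y'\in Y$ the Zariski tangent space of $\sB$ at $\varphi(y')$ has dimension $\mu$. The
component $\sB'$ is pure dimensional and contains $\varphi(y')$, so $\dim\sB'\le\mu$. The
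completion of an analytic local domain is a domain of the same dimension. Hence the surjection
$\overline\psi$ is an isomorphism, and $\sB'$ is smooth of dimension $\mu$.

Comparing with the dimension of the tangent space, we see that $\sB=\sB'$ near $\varphi(y')$. So
no other component contains the image of $\varphi$, and Item 1 is proved. Finally, $\sB$ is smooth
if and only if its embedding dimension equals $\dim\sB'=\mu$. By Lemmas~\ref{differentials} and
\ref{split}, this happens if and only if $R^2f_*T_f$ is free at $y$.
\end{proof}

\begin{example}
Let $Z$ be a compact K\"ahler manifold and let $\mathcal V$ be a globally generated vector bundle
on $Z$ with $\det\mathcal V=K_Z^{-1}$. The universal zero locus
$X\subset Z\times H^0(Z,\mathcal V)$ is a K\"ahler manifold with trivial canonical bundle. Its
projection to $H^0(Z,\mathcal V)$ is flat near every fibre of the expected dimension. So
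Theorem~\ref{thmD} applies to every zero scheme of the expected dimension, whatever its
singularities.

The smoothness of the total space cannot be dropped. The union of six general lines through a
point of $\PP^5$ is a smoothable curve with trivial dualizing sheaf. Up to a smooth factor, the
base of its semiuniversal deformation is the affine cone over the Grassmannian $G(2,5)$
\cite{LP}, which is irreducible and singular.
\end{example}

\end{document}
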